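\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{iprop}{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator*{\avg}{avg}
\def\A{\mathbf{A}}
\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\PP{\mathbf{P}}
\def\N{\mathrm{N}}
\def\St{\mathrm{St}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cW{\mathcal{W}}
\def\sR{\mathscr{R}}
\def\sH{\mathscr{H}}
\def\sG{\mathscr{G}}
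\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fl{\mathfrak{l}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\hT{\mathsf{T}}
\def\hU{\mathsf{U}}
\def\hW{\mathsf{W}}
\def\he{\mathsf{e}}

\begin{document}

\title{Beyond the Leading Term in the Gross--Stark Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gross--Stark formula, proved by Dasgupta, Kakde and Ventullo, gives the coefficient of $s^r$ in the $p$-adic $L$-function of a totally odd character with $r$ trivial zeros. We compute the coefficient of $s^{r+1}$ for the quadratic character of an arbitrary CM field, for every prime $p$ and every $r$. It is a derived $p$-adic height of a CM point on a Shimura curve. The case $r=0$ is a $p$-adic Chowla--Selberg formula over totally real fields.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$, let $p$ be a prime, and let $\chi$ be a totally odd character of $F$ of finite order. Let $\omega$ be the Teichm\"uller character. In the interpolation formula for the Deligne--Ribet function $L_p(\chi\omega,s)$ at $s=0$, one Euler factor vanishes for each prime in
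\[ R=\{\fp\mid p:\chi(\fp)=1\}=\{\fp_1,\dots,\fp_r\}. \]
Gross \cite{gross} predicted that the $r$th derivative is given by the regulator
\[ \sR_p(\chi)=\frac{\det(-\ell_{\fp_i}(u_j))}{\det(\ord_{\fp_i}(u_j))},\qquad \ell_{\fp}=\log_p\circ\Norm_{F_\fp/\Q_p}. \]
Here $\log_p p=0$, the $u_j$ form a basis of the $\chi^{-1}$-part of the $p$-units of the field cut out by $\chi$, and a prime $\fP_i$ of that field has been chosen above each $\fp_i$. His prediction is now a theorem.

\begin{ithm}[Dasgupta--Kakde--Ventullo \cite{dkv}] \label{t:dkv}
We have
\[ L_p(\chi\omega,s)=L(\chi,0)\prod_{\fp\mid p,\ \fp\notin R}(1-\chi(\fp))\cdot\sR_p(\chi)\,s^r+O(s^{r+1}). \]
\end{ithm}

The vanishing of the lower coefficients is proved in \cite{cd} and \cite{spiess2}, and the case $r=1$ in \cite{ddp} and \cite{v}. Theorem~\ref{t:dkv} has since been refined integrally, up to the minus part of the equivariant Tamagawa number conjecture for abelian CM extensions \cite{dk}, \cite{bbds}, \cite{dks}. These refinements compare the $p$-adic $L$-function with an algebraic determinant and control the ratio at $s=0$, but they do not evaluate its derivative. The nonvanishing of $\sR_p(\chi)$ would follow from the recently announced algebraic independence of $p$-adic logarithms (see the account in \cite{feng}). We do not use it.

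This paper determines the next coefficient when $\chi$ is the quadratic character of a CM extension $K/F$, as we assume from now on. Choose a finite set $\Sigma$ of primes of $F$ such that
\begin{itemize}
\item no prime of $\Sigma$ splits in $K$, and $\#\Sigma+d$ is odd;
\item $S=\Sigma\cup R$ contains the primes above $p$ and the primes ramified in $K$.
\end{itemize}
Such sets always exist. Put
\begin{align*}
L_\Sigma(\chi,0)&=L(\chi,0)\prod_{v\in\Sigma}(1-\chi(v))\ \in\Q^*,\\
L_{p,\Sigma}(s)&=L_p(\chi\omega,s)\prod_{v\in\Sigma,\ v\nmid p}(1-\chi(v)\langle\N v\rangle^{-s}).
\end{align*}
In \S\ref{s:height} we define a number $\sH_{p,\Sigma}(\chi)\in\Q_p$, the \emph{derived height} of a CM point on the Shimura curve of discriminant $\Sigma$. Its definition involves no $L$-values. Our main result is the following.

\begin{ithm} \label{t:main}
For every CM extension $K/F$, every prime $p$ and every $\Sigma$ as above,
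\[ \frac{L_{p,\Sigma}(s)}{L_\Sigma(\chi,0)}=\sR_p(\chi)\,s^r+\sH_{p,\Sigma}(\chi)\,s^{r+1}+O(s^{r+2}). \]
\end{ithm}

The prime $p$ may be $2$, and it may ramify in $F$ or in $K$. For $r=0$, Theorem~\ref{t:main} is the $p$-adic counterpart of the formula of Yuan and Zhang \cite{yz} for the height of a CM point, which underlies their proof of the averaged form of Colmez's conjecture \cite{colmez} (see also \cite{aghm}). When $F=\Q$, the first derivative of $L_p(\chi\omega,s)$ is related to $p$-adic periods by work of Ferrero--Greenberg \cite{fg}, Coleman \cite{colemanf} and Ogus \cite{ogus}. When moreover $p$ splits, the function can be studied through elliptic units \cite{grossf}. Over general $F$, conjectures relating first derivatives to $p$-adic periods were made by Kashio and Yoshida \cite{ky}.

\begin{remark}
Let $\eta$ be any totally odd character of $F$, cutting out a CM field $K'$. The $p$-adic $L$-function of the quadratic character of $K'/K'^+$ is the product of the $L_p(\eta'\omega,s)$ over the odd characters $\eta'$ of $\Gal(K'/F)$. Theorem~\ref{t:main} therefore gives two terms of this product. We do not obtain the second term of an individual factor whose character has order greater than $2$. Nor do we compare the periods used below with the crystalline periods of CM abelian varieties.
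\end{remark}

The rest of the introduction defines the derived height and outlines the proof. We write $\A$ for the finite ad\`eles of $F$. Subscripts $v$, $R$ select components of an adelic object, and superscripts remove them. For $v\nmid p$ put $\ell_v(x)=-\ord_v(x)\log_p\N v$. Then $\ell=\sum_v\ell_v\colon\A^*\to\Z_p$ vanishes on $F^*$. We extend each $\ell_v$ to $\overline{F}_v^*$ by $\ell_v(x)=\ell_v(\Norm_{L/F_v}x)/[L:F_v]$ for $x\in L^*$. We denote a uniformizer of $F_v$ by $\varpi_v$.

\subsection{The Regulator as an Integral} \label{s:integral}

We use the cocycles of Spiess \cite{spiess1}, in the manner of Dasgupta--Spiess \cite{ds}. Let $T$ be the torus $K^*/F^*$ over $F$. For $\fp=\fp_i$, identify $T(F_\fp)$ with $F_\fp^*$ by $t\mapsto t/\bar t\in K_{\fP_i}$, and let it act on $\PP^1(F_\fp)$ by multiplication. Write $T_R=\prod_{\fp\in R}T(F_\fp)$.

Let $\St_\fp$ be the group of locally constant functions $\PP^1(F_\fp)\to\Z$ modulo constants. We identify it with the compactly supported locally constant functions on $F_\fp$. Put $\St=\bigotimes_{\fp\in R}\St_\fp$, so that $\St=\Z$ if $r=0$. A \emph{measure} is a bounded homomorphism $\St\to\Q_p$. It extends to the continuous compactly supported functions on $F_R=\prod_{\fp\in R}F_\fp$. An example is
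\[ \delta=\bigotimes_{\fp\in R}(\delta_0-\delta_\infty). \]

For $t\in F_\fp^*$ the function
\[ c_\fp(t)=(1-t)(-\ell_\fp\cdot 1_{\cO_\fp}) \]
is equal to $-\ell_\fp(t)$ near $0$, so it extends continuously to $F_\fp$. This defines a $1$-cocycle $c_\fp$. Let $u_i\in T(F)$ be the class of a generator of $\fP_i^{h_i}$, for some $h_i>0$. Let $\Gamma\cong\Z^r$ be the group generated by the $u_i$, and put $h=h_1\cdots h_r$. Evaluating the cup product on the fundamental cycle of $\Gamma$ gives a function on $F_R$,
\[ \vartheta=\sum_{\pi\in S_r}\sgn(\pi)\,(c_{\fp_1}\cup\dots\cup c_{\fp_r})(u_{\pi(1)},\dots,u_{\pi(r)}). \]
For a $\Gamma$-invariant measure $\mu$ we set
\[ I(\mu)=\mu(\vartheta)/h. \]
When $r=0$ this is $\mu(1)$. Evaluating $\vartheta$ at the origin gives
\begin{equation} \label{e:Idelta}
I(\delta)=\sR_p(\chi).
\end{equation}
The cup product is a cocycle on the abelian group $T_R$. Hence the class of $\vartheta$ in the $\Gamma$-coinvariants of $\St/p^N$ is fixed by $T_R$ for every $N$, and $I(t\mu)=I(\mu)$ for $t\in T_R$.

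\subsection{The Derived Height} \label{s:height}

Let $B$ be a quaternion algebra over $F$ ramified exactly at $\Sigma$ and at all real places but one. It is a division algebra. Fix an embedding $K\subset B$ and let $G=B^*/F^*\supset T$. Define $U=\prod U_v\subset G(\A)$ as follows.
\begin{itemize}
\item For $v\in\Sigma$, let $U_v=G(F_v)$.
\item For $v\notin S$, let $U_v$ be the image of the units of a maximal order containing $\cO_{K,v}$.
\item For $\fp\in R$, identify $G(F_\fp)$ with $\mathrm{PGL}_2(F_\fp)$ so as to extend the action of $T(F_\fp)$ on $\PP^1(F_\fp)$. Let $U_\fp$ be the stabilizer of $\cO_\fp\subset\PP^1(F_\fp)$, an Iwahori subgroup.
\end{itemize}
Let $X/F$ be the Shimura curve of level $U$. It is projective, with
\[ X(\C)=G(F)\backslash(\C-\mathbf{R})\times G(\A)/U. \]
If $z_0$ is a fixed point of $T(F)$, the CM points $P_g=[z_0,g]$ are indexed by $T(F)\backslash G(\A)/U$. By Shimura's reciprocity law, $\Gal(\overline F/K)$ acts on them by left translation through its quotient $T(F)\backslash T(\A)$.

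For every prime $w$ of $K$, above $v$ say, fix an embedding $\overline F\subset\overline F_v$ inducing it. If $v\notin R$, there is a distinguished $v$-adic coordinate $\zeta$ vanishing at $P_g$ (see \S\ref{s:local}).
\begin{itemize}
\item If $v\notin S$, pass to a cover of $X$ with small level away from $v$. Let $\zeta$ identify the residue disc of $P_g$ with the open unit disc.
\item If $v\in\Sigma$, then $X$ is uniformized by Drinfeld's half plane, and $P_g$ is the image of a point $z_v\in K_w-F_v$. Let $\zeta=(z-z_v)/(z-\bar z_v)$.
\end{itemize}
By a \emph{function} on $X$ we mean a rational function that is nonzero on each geometric component. If $f=\Omega\zeta^j+\cdots$ with $\Omega\ne0$, put
\[ \ord(f,g)=j,\qquad \ell_w(f,g)=\ell_v(\Omega). \]
The integer $j$ does not depend on $w$. The choices in $\zeta$ change $\Omega$ by a unit if $v\notin S$, and by an element of $K_w$ of norm one if $v\in\Sigma$. So $\ell_w(f,g)$ depends only on $f$ and $P_g$.

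Hecke operators act multiplicatively on functions. For $\fp\in R$ let
\[ \hU_\fp=\sum_{a \bmod \fp}\begin{pmatrix}\varpi_\fp&a\\0&1\end{pmatrix},\qquad \hW_\fp=\begin{pmatrix}0&1\\ \varpi_\fp&0\end{pmatrix}. \]
Call $f$ \emph{harmonic} if it is defined over $K$ and satisfies $\hU_\fp f=f$ and $\hW_\fp f=f^{-1}$ for all $\fp\in R$. The first operator subdivides a ball $g\cO_\fp$, and the second replaces it by its complement. As for the Heegner distributions of Bertolini--Darmon \cite{bd}, it follows that for harmonic $f$ and $t\in T(\A)$ the rules
\[ 1_{g\cO_R}\longmapsto\ord(f,g),\qquad \mu_{f,w,t}\colon 1_{g\cO_R}\longmapsto\ell_w(f,tg)\qquad(g\in G(F_R)) \]
define homomorphisms on $\St$. We check in Lemma~\ref{l:conv} that the first is $m(f)\delta$ for an integer $m(f)$, that the second is a $\Gamma$-invariant measure, and that the series
\begin{equation} \label{e:Hdef}
\sH(f)=\sum_{v\notin R}\sH_v(f),\qquad \sH_v(f)=\avg_{w\mid v}\ \avg_{t\in T(F)\backslash T(\A)} I(\mu_{f,w,t})
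\end{equation}
converges. The second average is over the finite group $T(F)\backslash T(\A)/T_R(U\cap T(\A))$, through which $I(\mu_{f,w,t})$ factors.

\begin{iprop} \label{p:indep}
There are harmonic functions with $m(f)\neq0$, and the quotient $\sH(f)/m(f)$ is the same for all of them.
\end{iprop}

We define $\sH_{p,\Sigma}(\chi)$ to be this quotient. When $r=0$, we may take for $f$ any function over $K$ vanishing at $P_1$. The sum (\ref{e:Hdef}) is then finite, and it computes the $p$-adic degree of the tangent line at $P_1$. Its terms with $v\mid p$ are logarithms of the $p$-adic periods $\Omega$, and the others are rational multiples of logarithms of primes. For $r>0$, we differentiate this degree along the ring class tower once for each prime of $R$.

\subsection{Outline of the Proof}

The independence in Proposition~\ref{p:indep} is a reciprocity law, which we prove in \S\ref{s:rec}. If $m(f)=0$, the values of $f$ at CM points form a norm-coherent system. We apply the product formula to a derivative of this system, of the kind constructed by Solomon \cite{solomon}. The terms at $R$ vanish by an argument with Coleman's norm operator \cite{coleman}.

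It then suffices to compute $\sH(f)$ for convenient functions. In \S\ref{s:function} we construct functions whose divisors are Hecke translates of the CM cycle itself, and in \S\ref{s:comp} we write their local terms as orbital integrals. In \S\ref{s:eis} the same sums appear as derivatives of Fourier coefficients of a product of two families of weight one Eisenstein series. The constant term of one factor contributes $L_{p,\Sigma}(s)/s^r$, and Hida theory supplies the relation between the two contributions.

This comparison follows the method of Gross and Zagier \cite{gz}, in the $p$-adic form of Perrin-Riou \cite{pr} and Disegni \cite{disegni}, and is organized like Jacquet's relative trace formula \cite{jacquet}. The idea of finding the logarithmic derivative of $L(\chi,s)$ in the self-intersection of the CM cycle is taken from \cite{yz}. Related uses of the ordinary projection appear in \cite{dpv} and \cite{daas}. Two further devices let us treat arbitrary $p$ and $r$. We combine all stabilizations of the Eisenstein series at $S$, which isolates a single quaternion algebra. At the primes of $R$ we take divided differences of stabilizations, which removes the trivial zeros and produces the integral $I$.

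\section{Local Structure of the Shimura Curve} \label{s:local}

We collect the facts about $X$ that we need. They come from Carayol's integral models \cite{carayol}, the uniformization theorem of \v{C}erednik and Drinfeld (see \cite{varshavsky}), and Gross's theory of canonical liftings \cite{grossc}. For the statements on CM points see \cite[\S5]{zhang} and \cite[Chapter 8]{yzz}.

A \emph{fine cover at $v$} is the curve obtained by replacing $U^v$ by a sufficiently small open subgroup. For $v\notin S$ the fine covers have smooth proper models over $\cO_v$ with \'etale transition maps, and the Hecke correspondence at $v$ is finite and flat over these models.

Suppose $v$ does not split in $K$. Let $B_{(v)}\supset K$ be the totally definite quaternion algebra whose set of ramified primes is the symmetric difference $\Sigma\triangle\{v\}$, and let $G_{(v)}=B_{(v)}^*/F^*$. Write $b\in B_{(v)}^*$ as $b_1+b_2$ with $b_1\in K$ and $b_2\in K^\perp$, and put
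\[ x(b)=\nr(b_2)/\nr(b),\qquad x^*=x/(x-1). \]
By Hilbert's Theorem 90, $x$ is a bijection from the double cosets in $T(F)\backslash G_{(v)}(F)/T(F)$ with $x(b)\neq0,1$ onto
\[ \Xi_v=\{x\in F:\ 0\ll x\ll1,\ \ \chi_u(x^*)=-1\iff u\in\Sigma\triangle\{v\}\}, \]
where $u$ runs over the primes of $F$. The group $T(F)\times T(F)$ acts freely on each of these double cosets. Over a field in which $T$ is diagonal, we have $b(0)/b(\infty)=x(b)^*$.

There is an isomorphism $G_{(v)}(\A^v)\cong G(\A^v)$, equal to the identity on $T(\A^v)$, for which (U1) and (U2) below hold. All four statements are compatible with changes of level and Hecke operators away from the prime in question.

\begin{enumerate}
\item[(U1)] Let $v\in\Sigma$, and let $\mathcal{H}_v=\PP^1-\PP^1(F_v)$. Over a finite extension of $F_v$,
\[ X^{\mathrm{an}}=G_{(v)}(F)\backslash\mathcal{H}_v\times G(\A^v)/U^v. \]
We have $P_g=[z_v,g^v]$, where $z_v$ is a fixed point of $T(F)$.

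\item[(U2)] Let $v\notin S$ be inert. The union of the supersingular residue discs is
\[ G_{(v)}(F)^0\backslash\mathbf{D}\times G(\A^v)/U^v, \]
where $\mathbf{D}$ is the open unit disc of Lubin and Tate and $G_{(v)}(F)^0$ consists of the $b$ with $\ord_v x(b)>0$. If $g_v\in U_v$, then $P_g=[0,g^v]$. For $b\in G_{(v)}(F)^0$ the point $b\cdot0$ has valuation $(\ord_vx(b)+1)/2$.

\item[(U3)] Let $v\notin S$ be split. If $P_g$ and $P_{g'}$ have the same reduction on a fine cover, then $g'^v\in T(F)g^vU^v$. If in addition $g_v,g'_v\in T(F_v)U_v$, the two points are equal.

\item[(U4)] Let $\fp\in R$. On a fine cover at $\fp$, the formal ordinary locus has an open and closed part $\mathcal{X}$, smooth over $\cO_\fp$, on which the level structure is the canonical subgroup. It has a finite flat endomorphism $\Phi$ of degree $\N\fp$ lifting Frobenius, and $\hU_\fp$ acts on functions as the norm along $\Phi$. There is a point $\xi\in\{0,\infty\}$, depending on the prime of $K$ above $\fp$, such that $P_g$ lies on $\mathcal{X}$ whenever $\xi\notin g_\fp\cO_\fp$. In that case $\Phi$ replaces the ball $g_\fp\cO_\fp$ by the next larger ball not containing $\xi$.
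\end{enumerate}

In particular, $\ell_w(f,\cdot)$ is compatible with the Hecke operators away from $v$, as we used in defining $\mu_{f,w,t}$.

\begin{lemma} \label{l:conv}
Let $f$ be harmonic. The homomorphism $1_{g\cO_R}\mapsto\ord(f,g)$ is an integer multiple $m(f)\delta$ of $\delta$. Each $\mu_{f,w,t}$ is a $\Gamma$-invariant measure, and the series (\ref{e:Hdef}) converges.
\end{lemma}

\begin{proof}
Since $f$ is defined over $K$, the first homomorphism is $T_R$-invariant. A ball in $F_\fp^*$ is a disjoint union of $\N\fp^n$ translates of a smaller ball, for every $n$. An invariant $\Z$-valued homomorphism therefore vanishes on the products of balls in $F_R$ that miss the origin, so it is a multiple of $\delta$.

The $\Gamma$-invariance of $\mu_{f,w,t}$ holds because $P_{t\gamma_Rg}=P_{tg}$ for $\gamma\in\Gamma$. If $v\in\Sigma$, the coefficients $\Omega$ lie in a fixed finite extension of $F_v$ by (U1), so $\mu_{f,w,t}$ is bounded. If $v\notin S$, the points $P_{tg}$ are defined over the maximal unramified extension of $F_v$, so $\mu_{f,w,t}$ has values in $\Z_p$. In that case $\mu_{f,w,t}(\vartheta)$ modulo $p^N$ involves a finite set of points, independent of $v$. At each of them $\ell_w(f,\cdot)$ vanishes for almost all $w$. Hence $\sH_v(f)\to0$.
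\end{proof}

\section{Reciprocity for Harmonic Functions} \label{s:rec}

Both $m$ and $\sH$ are homomorphisms on the group of harmonic functions. The independence asserted in Proposition~\ref{p:indep} is therefore a consequence of the following result.

\begin{prop} \label{p:rec}
If $f$ is harmonic and $m(f)=0$, then $\sH(f)=0$.
\end{prop}

Throughout this section $f$ is harmonic with $m(f)=0$. It then has no zero or pole at the points $P_g$ with $g\in G(F_R)$, and it defines a homomorphism
\[ \mathbf{y}\colon\St\longrightarrow\overline F^*,\qquad \mathbf{y}(1_{g\cO_R})=f(P_g). \]

We use Kummer theory in the following form. Let a group $\Pi$ act on a torsion-free abelian group $M$ and on an algebraically closed field $L$ of characteristic zero. Let $\mathbf{z}\colon M\to L^*$ be an equivariant homomorphism. Pulling back the Kummer sequence by $\mathbf{z}$ and reducing modulo $p^N$ gives an extension of $M/p^N$ by $\mu_{p^N}$. We write
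\[ \partial_{\mathbf{z}}\colon H^i(\Pi,M/p^N)\longrightarrow H^{i+1}(\Pi,\mu_{p^N}) \]
for its connecting map, which is functorial in $M$.

\subsection{The Local Term at a Prime of $R$}

Fix $\fp\in R$ and a prime of $K$ above it. Let $\cW$ be the Weil group of $F_\fp$. Reciprocity gives a map $t\colon\cW\to T(F_\fp)$ with $\sigma P_g=P_{t(\sigma)g}$. Write $\St=\St_\fp\otimes\St^\fp$. For $\phi\in\St^\fp$, the map $\mathbf{y}_\phi=\mathbf{y}(\,\cdot\otimes\phi)$ on $\St_\fp$ is $\cW$-equivariant.

\begin{lemma} \label{l:coleman}
We have $\partial_{\mathbf{y}_\phi}(c_\fp)=0$ in $H^2(\cW,\mu_{p^N})$.
\end{lemma}

\begin{proof}
By additivity we may assume that $\phi$ is the characteristic function of a product of balls. Then $\mathbf{y}_\phi(1_e)=f(P_e)$ for balls $e=g_\fp\cO_\fp$, where $P_e=P_{g_\fp g^\fp}$ with $g^\fp$ fixed. We work on a fine cover, with the notation of (U4), and consider only balls not containing $\xi$. They generate $\St_\fp$, subject to the relations that each is the sum of its $\N\fp$ maximal proper subballs. Give each such ball a depth $n(e)\in\Z$, increasing by $1$ on passage to a maximal proper subball. Let $\xi'$ be the other fixed point of $T(F_\fp)$.

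Write $\fp=\fp_i$. A suitable power of $u_i$ is close to $1$ away from $\fp$. Its $\fp$-component $t_0$ satisfies
\[ P_{t_0e}=P_e,\qquad n(t_0e)=n(e)-a \]
for all $e$, with a fixed $a\neq0$. Thus $P_e$ is periodic under $\Phi$ when $\xi'\in e$. As a lift of Frobenius, $\Phi$ strictly decreases distances within residue discs. Each disc therefore contains at most one periodic point.

Let $\sigma\in\cW$ lift the $j$th power of Frobenius. We claim that
\begin{equation} \label{e:depth}
n(t(\sigma)e)=n(e)-j.
\end{equation}
It suffices to check this for $j\geq0$ and $\xi'\in e$. Then $\sigma P_e$ and $\Phi^jP_e$ are periodic and congruent, hence equal. This holds on every fine cover, and $T(F)$ is discrete in $T(\A)$. So the corresponding balls are equal, which proves (\ref{e:depth}).

All the $P_e$ reduce to the same closed point of $\mathcal{X}$. Let $\cA_0$ be the completed local ring there. Let $\breve\cO$ be the completion of the maximal unramified extension of $\cO_\fp$, and put $\cA=\cA_0\,\hat\otimes\,\breve\cO$. This is a finite product of power series rings over $\breve\cO$. Let $\varphi$ be the Frobenius of $\breve\cO$, acting on $\cA$, and let $\mathcal{N}$ be the norm along $\Phi$. These commute.

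We have $\mathcal{N}f=f$. The divisor of $f$ on the residue discs in question is finite and invariant under $\Phi_*$, so it is supported on periodic points. These are the points $P_e$ with $\xi'\in e$, where $f$ has no zero or pole. Moreover $\mathcal{N}$ multiplies the order of $f$ along the special fibre by $\N\fp$, so that order is zero. Hence $f\in\cA_0^*$.

Since $\Phi$ lifts Frobenius, $\mathcal{N}\alpha\equiv\varphi\alpha\pmod{\fp}$ for $\alpha\in\cA^*$, and $\mathcal{N}(1+\fp^i\cA)\subset1+\fp^{i+1}\cA$ for $i\geq1$. By successive approximation, reduction is an isomorphism
\[ \{\alpha\in\cA^*:\mathcal{N}\alpha=\varphi\alpha\}\ \cong\ (\cA/\fp\cA)^*. \]
Lang's theorem shows that $\varphi^a-1$ is surjective on the right side, and $f$ belongs to the left side. So $f=\varphi^a\alpha/\alpha$ with $\mathcal{N}\alpha=\varphi\alpha$. Define
\[ \mathbf{z}(1_e)=(\varphi^{-n(e)}\alpha)(P_e), \]
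with values in an algebraic closure of $\breve\cO[1/p]$. The equation $\mathcal{N}\alpha=\varphi\alpha$ shows that $\mathbf{z}$ is a homomorphism on $\St_\fp$. It is $\cW$-equivariant by (\ref{e:depth}), and $\mathbf{y}_\phi=\mathbf{z}\circ(t_0-1)$. Since $T(F_\fp)$ is abelian, $(t_0-1)c_\fp$ is a coboundary. Therefore $\partial_{\mathbf{y}_\phi}(c_\fp)=\partial_{\mathbf{z}}((t_0-1)c_\fp)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:rec}}

Let $H_\infty/K$ be the abelian extension with group $T(F)\backslash T(\A)/(U^R\cap T(\A^R))$, and let $H$ be the subfield fixed by $T_R$. Then $H/K$ is finite and $\Gal(H_\infty/H)=T_R/\Gamma_1$, where $\Gamma_1=T(F)\cap U^R$ contains $\Gamma$. The extension $H_\infty/K$ is unramified outside $R$, and the primes above $\Sigma$ split completely in it. The primes above $R$ split completely in $H$. The map $\mathbf{y}$ has values in $H_\infty^*$ and is $\Gamma_1$-invariant.

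Complex conjugation acts on $\Gal(H_\infty/K)$ by inversion, so $H_\infty$ contains only finitely many roots of unity. After replacing $f$ by a power, we may thus assume that $\mathbf{y}$ factors through the maximal torsion-free quotient $M$ of $\St_{\Gamma_1}$. By \S\ref{s:integral}, the image of $\vartheta$ in $M/p^N$ is Galois invariant. Put
\[ \kappa=\partial_{\mathbf{y}}(\vartheta)\in H^1(H,\mu_{p^N})=H^*/(H^*)^{p^N}. \]
The product formula gives
\begin{equation} \label{e:product}
\sum_{w'}\ell_v(\Norm_{H_{w'}/F_v}\kappa)=0\quad\text{in }\Z/p^N,
\end{equation}
where $w'$ runs over the primes of $H$ and $v$ is the prime of $F$ below $w'$.

Suppose $v\notin R$. In $H_\infty^*/(H_\infty^*)^{p^N}$ we have $\kappa=\mathbf{y}(\vartheta)$. Now $H_\infty/H$ is unramified at $w'$, and is split at $w'$ if $v\mid p$. So $[H_{w'}:F_v]\,\ell_v$ is $\Z_p$-valued on $H_\infty^*$. The term at $w'$ is therefore $[H_{w'}:F_v]\,\mu_{f,w,t}(\vartheta)$, for a pair $(w,t)$ corresponding to $w'$. These terms add up to $[H:F]\,h\,\sH(f)$ modulo $p^N$.

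Suppose $v=\fp\in R$, and write $\lambda=-\ell_\fp$ on $T(F_\fp)=F_\fp^*$. By local class field theory, the term at $w'$ is the invariant of $\partial_{\mathbf{y}}(\lambda\cup\vartheta)$, up to sign. As the coefficients are finite, it may be computed on the Weil group. The function
\[ \beta(t)=(1-t)(\lambda^2 1_{\cO_\fp})-2\lambda(t)\,\lambda 1_{\cO_\fp} \]
is constant near $0$, so $\beta$ is a cochain with values in $\St_\fp/p^N$. Its coboundary is $2c_\fp\cup\lambda$.

Pull this relation back along the product map $T(F_\fp)\times\Gamma\to T_R$. Then $\lambda$ becomes $\lambda+\lambda_\Gamma$, where $\lambda_\Gamma$ is inflated from $\Gamma$. The cup product $c^\fp$ of the remaining cocycles $c_{\fp_j}$ is also inflated from $\Gamma$. We obtain
\[ 2\,c_\fp\cup\lambda\cup c^\fp=-2\,c_\fp\cup(\lambda_\Gamma\cup c^\fp)\quad\text{in }H^{r+1}(T(F_\fp)\times\Gamma,M/p^N). \]
Take the slant product with the fundamental cycle of $\Gamma$. The left side gives $\pm2\lambda\cup\vartheta$. On the right, $\lambda_\Gamma\cup c^\fp$ is an $r$-cocycle that vanishes whenever one of its arguments lies in $T(F_\fp)$. So the right side gives $\pm2c_\fp\otimes\phi$, where $\phi\in\St^\fp/p^N$ is the value of $\lambda_\Gamma\cup c^\fp$ on the fundamental cycle. By Lemma~\ref{l:coleman}, twice the term at $w'$ is zero.

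Equation (\ref{e:product}) now gives $2[H:F]\,h\,\sH(f)\equiv0\pmod{p^N}$ for every $N$. Hence $\sH(f)=0$. \qed

\section{Products of Eisenstein Families} \label{s:eis}

Fix a prime $\fl\notin S$ that splits in $K$. Let $\T=\Z[\hT_1]$ be the spherical Hecke algebra of $\mathrm{PGL}_2(F_\fl)$. It has a basis $(\hT_k)_{k\geq0}$, where $\hT_k$ is the characteristic function of the image of the integral matrices with determinant of valuation $k$. Define linear forms on $\T$ by
\[ m(\hT_k)=k+1,\qquad m'(\hT_k)=k(k+1)/2. \]

For $k\geq0$ and $n\geq1$, let $y=y(k,n)$ be the id\`ele with component $\varpi_\fl^k$ at $\fl$, component $p^{n!}$ at $v\mid p$, component $\varpi_v^{n!}$ at the other $v\in S$, and $1$ elsewhere. For $x\in F-\{0,1\}$ put
\[ O_u(x)=\begin{cases}
\rho_u(xy_u)\,\rho_u((1-x)y_u)&u\notin S,\\
\frac12(1-\chi_u(x^*))&u\in\Sigma,\\
-\ell_u(x^*)&u\in R,
\end{cases}
\qquad\text{where }\ \rho_u(z)=\sum_{j=0}^{\ord_uz}\chi(u)^j. \]
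For $v$ not split in $K$ put
\[ \nu_v(x)=\begin{cases}
\ell_v(x)&v\in\Sigma,\\
(\ord_vx+1)\,\ell_v(\varpi_v)&v\notin\Sigma,\ \ord_vx>0,\\
0&\text{otherwise}.
\end{cases} \]
Define a linear form $A_n\colon\T\to\Z_p$ by the finite sum
\begin{equation} \label{e:An}
A_n(\hT_k)=\sum_{v\text{ not split}}\ \ \sum_{\substack{x\in\Xi_v\\ xy\text{ integral}}}\nu_v(x)\prod_{u\neq v}O_u(x).
\end{equation}
By Theorem~\ref{t:dkv} we may write
\[ L_{p,\Sigma}(s)=s^r(L_0+L_1s+\cdots),\qquad L_0=L_\Sigma(\chi,0)\,\sR_p(\chi). \]
The goal of this section is the following.

\begin{prop} \label{p:analytic}
There is a nonzero ideal $\fb\subset\T\otimes\Q_p$ such that for all $Q\in\fb$,
\[ \lim_{n\to\infty}A_n(Q)=2^{2-d-\#\Sigma}\bigl(L_1\,m(Q)+L_0\,m'(Q)\log_p\N\fl\bigr). \]
\end{prop}

\subsection{Stabilizations in Weight One}

We index the Fourier coefficients $a(y,\cdot)$ of a Hilbert modular form of parallel weight by $y\in\A^*$. They are normalized so that for a newform, $a(y,\cdot)$ is the Hecke eigenvalue at the ideal of $y$. We write $a_0(y,\cdot)$ for the constant term at the corresponding infinite cusp. For forms $E$ and $E'$ of weight one,
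\begin{equation} \label{e:conv}
a(y,EE')=a_0(y,E)a(y,E')+a(y,E)a_0(y,E')+\sum_{0\ll x\ll1}a(xy,E)\,a((1-x)y,E').
\end{equation}

Let $\Delta=\ell(\A^*)\cong\Z_p$, and regard characters $\psi$ of $\Delta$ as id\`ele class characters. For $J\subset S$ define $a_J(y,\psi)=\prod_va_{J,v}(y_v,\psi)$. The local factor is zero unless $y_v\in\cO_v$, in which case it is
\[ a_{J,v}(y_v,\psi)=\begin{cases}
\sum_{i+j=\ord_vy_v}\psi_v(\varpi_v)^{i-j}\chi(v)^j&v\notin S,\\
\psi_v(y_v)&v\in S-J,\\
\chi_v\psi_v^{-1}(y_v)&v\in J.
\end{cases} \]
Families of this kind go back to Katz's Eisenstein measure \cite{katz}. Call $\psi$ \emph{admissible} if it has finite order and $\psi_v^2\neq\chi_v$ for all $v\in S$. Since $\ell_v\neq0$, this excludes only finitely many characters of finite order.

\begin{lemma} \label{l:eis}
For admissible $\psi$, the $a_J(y,\psi)$ are the Fourier coefficients of a holomorphic form $E_J(\psi)$ of weight one and central character $\chi$. Its level away from $p$ is independent of $\psi$ and supported on $S$. At $p$ it transforms by a character of the diagonal entries under some group $\Gamma_0(p^i)$. Its constant terms are
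\[ a_0(y,E_J(\psi))=\begin{cases}
2^{-d}L_S(\chi\psi^{-2},0)\,\psi(y)&J=\emptyset,\\
2^{-d}L_S(\chi\psi^{2},0)\,\chi\psi^{-1}(y)&J=S,\\
0&\text{otherwise},
\end{cases} \]
where $L_S$ omits the Euler factors at $S$.
\end{lemma}

\begin{proof}
The weight one Eisenstein series attached to the pair $(\psi,\chi\psi^{-1})$ generates the product of the irreducible principal series $\pi(\psi_v,\chi_v\psi_v^{-1})$. Each $|\cdot|_v^{1/2}a_{J,v}$ lies in the local Kirillov model, and this defines $E_J(\psi)$. For $v\in S$ the local vector is a twist of a new vector or of a stabilized spherical vector. This gives the statements on the level.

The forms $E_\emptyset(\psi)$ and $E_S(\psi)$ are twists of the series $E_1(1,\chi\psi^{-2})$ and $E_1(1,\chi\psi^{2})$ with modulus divisible by every prime of $S$. Their constant terms are recalled in \cite[\S3.1]{dkv}. In general, the constant term is a sum of two functionals on the Jacquet module, which transform in $y$ by $\psi$ and by $\chi\psi^{-1}$. The image in the Jacquet module of our vector at $v\in S$ transforms by $\psi_v$ if $v\notin J$, and by $\chi_v\psi_v^{-1}$ if $v\in J$. These characters are distinct. So the first functional vanishes on $E_J(\psi)$ if $J\neq\emptyset$, and the second vanishes if $J\neq S$.
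\end{proof}

Let $\Lambda=\Z_p[[\Delta\times\Delta]]$, with augmentation ideal $\mathfrak{I}$. The characters $\psi=\exp(s\ell)$ and $\psi'=\exp(s'\ell)$ give a continuous map $\Lambda\to\Z_p[[s,s']]$. By Deligne--Ribet \cite{dr}, the numbers $L_S(\chi\psi^{\pm2},0)$ are interpolated by a fraction whose denominator lies outside $\mathfrak{I}$. At $\psi=\exp(s\ell)$ this fraction becomes $L_{p,\Sigma}(\pm2s)$. In view of (\ref{e:conv}), there are thus $\theta\in\Lambda-\mathfrak{I}$ and families of coefficients $\sG_{J,J'}\in\prod_{y}\Lambda$ that specialize to those of
\[ \theta(\psi,\psi')\,E_J(\psi)E_{J'}(\psi') \]
at all admissible pairs. These specializations have weight two and trivial central character. So $\T$ acts on such families by the usual formulas, and $a(y,\hT_k\sG)=a(y\varpi_\fl^k,\sG)$ when $y_\fl=1$. The operator $\hU_p$ multiplies the components of $y$ above $p$ by $p$.

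\begin{lemma} \label{l:hida}
The limit $\he\sG_{J,J'}=\lim\hU_p^{n!}\sG_{J,J'}$ exists, uniformly in $y$. There is a nonzero $Q_1\in\T\otimes\Z_p$ such that all coefficients of $Q_1\he\sG_{J,J'}$ lie in $\mathfrak{I}^{2r+2}$, for all $J,J'$.
\end{lemma}

\begin{proof}
The limit exists uniformly at each admissible specialization, since $\hU_p$ preserves integrality and the space of classical forms is finite-dimensional. These specializations separate the points of the compact ring $\Lambda$, so they define its topology. This proves the first statement.

We next use Hida's bound \cite{hida}. In weight two and fixed level away from $p$, the image of $\he$ on the forms that transform under $\Gamma_0(p^i)$ by a character of the diagonal entries has dimension at most a constant $C$, independent of $i$ and of the character. This includes the Eisenstein series. Indeed, the forms embed in $H^d$ of the Hilbert modular variety with coefficients in the character, and modulo the maximal ideal the ordinary part of that group is computed at level $\Gamma_0(p)$.

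It follows that the $\Lambda$-module $\mathcal{M}$ spanned by $\T\he\sG_{J,J'}$ has rank at most $C$, because a nonzero minor of coefficients remains nonzero at some admissible pair. So $\mathcal{M}$ embeds in a finite product of copies of $\Lambda$ and is finitely generated. Some monic polynomial in $\hT_1$ over $\Z_p$ then maps $\mathcal{M}$ into $\mathfrak{I}\mathcal{M}$. We take for $Q_1$ the product of the $(2r+2)$th powers of these polynomials.
\end{proof}

\subsection{Proof of Proposition~\ref{p:analytic}}

Take $\psi=\exp(s\ell)$ and $\psi'=\exp(s'\ell)$. Consider the local expressions
\begin{align*}
&\tfrac12\Bigl(\psi_v(x)\,\psi'_v(1-x)-\chi_v(-1)\,(\chi_v\psi_v^{-1})(x)\,(\chi_v\psi_v'^{-1})(1-x)\Bigr)&&(v\in\Sigma),\\
&\psi_v(x)\,\frac{\psi'_v(1-x)-\psi_v'^{-1}(1-x)}{2s'}-\frac{\psi_v(x)-\psi_v^{-1}(x)}{2s}\,\psi'_v(1-x)&&(v\in R).
\end{align*}
At $s=s'=0$ they equal $O_v(x)$. Expand their product over $S$. When $xy$ is integral, each monomial is a constant multiple of
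\[ \prod_{v\in S}a_{J,v}(xy_v,\psi)\,a_{J',v}((1-x)y_v,\psi') \]
for a pair $(J,J')$. Let $\beta_{J,J'}$ be the total coefficient of this pair. It depends on $n$ but not on $k$, and $2^{\#S}(ss')^r\beta_{J,J'}\in\Z_p[[s,s']]$. Define a linear function $\Psi_n$ on $\T$ by
\[ \Psi_n(\hT_k)=\theta^{-1}\sum_{J,J'}\beta_{J,J'}\,a(y(k,n),\sG_{J,J'}). \]
We examine the three parts of (\ref{e:conv}) in this sum. Each will be seen to lie in $\Q_p[[s,s']]$, and we compute its derivative in $s$ at the origin.

\emph{The terms with $0\ll x\ll1$.} Such a term vanishes unless $xy$ is integral. In that case it is a product of local factors whose values at the origin are the $O_u(x)$. Since $x^*$ is totally negative, the number of primes $u$ with $\chi_u(x^*)=-1$ has the parity of $d$. This set of primes therefore differs from $\Sigma$ at an odd number of places, and $O_u(x)=0$ at each of them. So the derivative vanishes unless $x\in\Xi_v$ for some $v$, and then only the factor at $v$ is differentiated.

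For $v\in\Sigma$ its derivative is $\ell_v(x)$. For $v\notin\Sigma$, exactly one of $\ord_vx$ and $\ord_v(1-x)$ is odd, and the other is zero. If $i=\ord_vx$ is odd, the derivative is
\[ \ell_v(\varpi_v)\sum_{j=0}^i(-1)^j(i-2j)=(i+1)\,\ell_v(\varpi_v). \]
Otherwise the factor vanishes identically on $s'=0$. In all cases we get $\nu_v(x)$, so these terms contribute $A_n(\hT_k)$.

\emph{The constant term of the first factor.} Only $J=\emptyset$ and $J=S$ occur. We have
\[ \prod_{v\in\Sigma}(-\chi_v(-1))=(-1)^{\#\Sigma+d}=-1. \]
By Lemma~\ref{l:eis}, this part is therefore
\[ 2^{-d-\#\Sigma}\,a_{\emptyset,\fl}(\varpi_\fl^k,\psi')\left(\frac{L_{p,\Sigma}(-2s)}{(-2s)^r}\langle\N\fl\rangle^{-ks}-\frac{L_{p,\Sigma}(2s)}{(2s)^r}\langle\N\fl\rangle^{ks}\right). \]
Its derivative is $-2^{-d-\#\Sigma}(k+1)(4L_1+2kL_0\log_p\N\fl)$.

\emph{The constant term of the second factor.} In the same way, this part is a power series in $s'$ times $a_{\emptyset,\fl}(\varpi_\fl^k,\psi)$. The latter is even in $s$, so the derivative is zero.

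Now let $Q\in\fb=Q_1(\T\otimes\Q_p)$. We have
\[ \theta\,\Psi_n(Q)=\sum_{J,J'}\beta_{J,J'}\,a(y(0,n),Q\sG_{J,J'}), \]
and $a(y(0,n),Q\sG_{J,J'})$ is a coefficient of $Q\hU_p^{n!}\sG_{J,J'}$. By Lemma~\ref{l:hida}, the Taylor coefficients of $(ss')^r\theta\,\Psi_n(Q)$ of total degree at most $2r+1$ tend to $0$. As $\theta$ does not vanish at the origin, the coefficient of $s$ in $\Psi_n(Q)$ tends to $0$. Adding the three contributions gives the proposition. \qed

\section{Construction of Harmonic Functions} \label{s:function}

\subsection{Hecke Translates of the CM Cycle}

Give $T(\A)$ the Haar measure for which each $T(F_v)\cap U_v$ has volume one. Define a function $D$ on $G(\A)$ by
\[ D(g)=1_{T(\A^R)U^R}(g^R)\cdot\delta(1_{g_R\cO_R}). \]
It is left invariant under $T(\A)$ and has finite support on $T(F)\backslash G(\A)/U$. It satisfies $\hU_\fp D=D$ and $\hW_\fp D=-D$ for $\fp\in R$. We regard it as a divisor on $X$ with rational coefficients, whose pullback to a fine cover has multiplicity $D(g)$ at $P_g$. For $Q\in\T$ we have
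\begin{equation} \label{e:QD}
(QD)(g)=D_Q(g^R)\,\delta(1_{g_R\cO_R}),\qquad D_Q(g^R)=\int_{T(\A^R)}(Q\otimes1_{U^{R,\fl}})(tg^R)\,dt.
\end{equation}
In particular $D_Q(1)=m(Q)$.

\begin{lemma} \label{l:m}
The linear form $m$ does not vanish on any nonzero ideal of $\T\otimes\C$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be the characteristic function of the axis of $T(F_\fl)$ in the tree of $\mathrm{PGL}_2(F_\fl)$. Divide the tree by an element of $T(F_\fl)$ that translates the axis by one step. On the quotient graph $\hT_1$ is self-adjoint, and $m(Q)=\langle Q\epsilon,\epsilon\rangle$. Hence $m(\overline QQ)=\|Q\epsilon\|^2$. If $Q$ has degree $k$, then $Q\epsilon$ is nonzero at distance $k$ from the axis. So $m(\overline QQ)>0$ for $Q\neq0$.
\end{proof}

For $v\in\Sigma$, let $\red$ be the reduction map from $\mathcal{H}_v$ to the Bruhat--Tits tree. Let $Y_v$ be the quotient of $G(\A^v)/U^v$ by the stabilizer of $\red(z_v)$ in $G_{(v)}(F)$. It is finite because $B_{(v)}$ has finite class number at every level. Choose a nonzero $Q_0\in\T$ such that
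\begin{itemize}
\item $Q_0$ kills the $\Z$-valued functions on the geometric components of $X$, and on each $Y_v$;
\item $Q_0D$ is the divisor of a function $f_0$ on $X_{\overline F}$.
\end{itemize}
For the second condition, note that $\Pic(X_{\overline F})$ is an extension of a lattice by the points of an abelian variety. It is therefore killed by a nonzero polynomial in $\hT_1$.

Let $\fa=Q_0^2\T$. For $Q=Q'Q_0^2\in\fa$ put $f_Q=Q'Q_0f_0$, a function with divisor $QD$. The functions $\hU_\fp f_0/f_0$, $f_0\cdot\hW_\fp f_0$ and $\sigma f_0/f_0$ for $\sigma\in\Gal(\overline F/K)$ have trivial divisor. They are locally constant, so $Q_0$ kills them. Thus $f_Q$ is harmonic, and
\begin{equation} \label{e:mf}
m(f_Q)=m(Q).
\end{equation}
Together with Lemma~\ref{l:m} and Proposition~\ref{p:rec}, this proves Proposition~\ref{p:indep}.

\subsection{Local Behavior of the Functions}

\begin{lemma} \label{l:good}
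Let $Q\in\fa$ and $v\notin S$.
\begin{enumerate}
\item If $v$ is inert and $g_v\in U_v$, then
\[ \ell_w(f_Q,g)=\tfrac12\sum_{1\neq b\in G_{(v)}(F)/T(F)}\nu_v(x(b))\,(QD)(b^{-1}g^v). \]
\item If $v\neq\fl$ is split, then $\sH_v(f_Q)=0$.
\item There is a homomorphism $m''\colon\fa\to\Q$ with $\sH_\fl(f_Q)=m''(Q)\,\sR_p(\chi)\log_p\N\fl$.
\end{enumerate}
\end{lemma}

\begin{proof}
The order of a function along the special fibre of a fine cover is a function on the geometric components. Its formation commutes with $\T$, also when $v=\fl$. It is therefore zero for $f_Q$. By Weierstrass preparation, on the residue disc of $P_g$ the function $f_Q$ is a unit of absolute value one times $\prod(\zeta-\zeta_i)^{n_i}$. So
\[ \ell_w(f_Q,g)=\ell_v(\varpi_v)\sum_{\zeta_i\neq0}n_i\ord_v(\zeta_i). \]
For $v\neq\fl$, every point of $QD$ has $v$-component in $T(F_v)U_v$. Statements 1 and 2 now follow from (U2) and (U3).

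For $v=\fl$, statement (U3) shows that $\mu_{f_Q,w,t}$ vanishes on every product of balls on which $\delta$ vanishes. As in Lemma~\ref{l:conv}, it is then an integer multiple of $\log_p\N\fl\cdot\delta$. Statement 3 follows from (\ref{e:Idelta}).
\end{proof}

\begin{lemma} \label{l:bad}
Let $Q\in\fa$ and $v\in\Sigma$. Then
\[ \ell_w(f_Q,g)=\lim_{j\to\infty}\ \tfrac12\sum_{\substack{1\neq b\in G_{(v)}(F)/T(F)\\ \ord_vx(b)\geq-j}}\nu_v(x(b))\,(QD)(b^{-1}g^v). \]
\end{lemma}

\begin{proof}
Let $\varepsilon_j(g)$ be the difference between $\ell_w(f_0,g)$ and the $j$th expression on the right, formed with $Q_0D$. All the constructions commute with $\T$, so it suffices to prove that $(Q_0\varepsilon_j)(g)\to0$. As $Q_0$ kills the functions on $Y_v$, this will follow if
\begin{equation} \label{e:eps}
\varepsilon_j(g)-\varepsilon_j(g')\to0\quad\text{whenever $g$ and $g'$ have the same image in $Y_v$}.
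\end{equation}

Fix $g$ and consider $\tilde f(z)=f_0([z,g^v])$ on $\mathcal{H}_v$. Its divisor has multiplicity $n(z')=(Q_0D)(b^{-1}g^v)$ at $z'=bz_v$. The degrees of a CM divisor on the fibres of $\red$ form a function on $Y_v$, compatibly with $\T$. So the divisor of $\tilde f$ has degree zero on every fibre. For a point $\tau$ of the tree put
\[ \pi_\tau(z)=\prod_{\red(z')=\tau}(z-z')^{n(z')}. \]
Choose a base point $z_*$, algebraic over $F_v$, outside the divisor. Each $\pi_\tau/\pi_\tau(z_*)$ is a product of cross-ratios, and tends to $1$ uniformly on affinoids as $\tau$ goes to infinity. Moreover $|\pi_\tau|$ is constant on the tree. The function $\log|\tilde f|$ on the tree is harmonic and invariant under a cocompact group, so it is constant as well. A bounded analytic function on $\mathcal{H}_v$ is constant, and therefore
\begin{equation} \label{e:theta}
\tilde f=C\prod_\tau\pi_\tau/\pi_\tau(z_*).
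\end{equation}

Let $z_1$ and $z'$ be distinct points in the orbit of $z_v$, say $z_1=b_1z_v$ and $z'=b_1bz_v$. Then
\[ x(b)=\frac{(z_1-z')(\bar z_1-\bar z')}{(z_1-\bar z_1)(z'-\bar z')}, \]
so that
\begin{equation} \label{e:cross}
\ell_v(z_1-z')=\tfrac12\ell_v(x(b))+\tfrac12\ell_v(z_1-\bar z_1)+\tfrac12\ell_v(z'-\bar z').
\end{equation}
The leading coefficient of $z-z_1$ in the coordinate $\zeta$ at $z_1$ is $z_1-\bar z_1$. Its logarithm is given by the right side of (\ref{e:cross}) with $z'=z_1$ and the first term omitted. The formula for $x(b)$ also shows that for large $j$, the condition $\ord_vx(b)\geq-j$ says that $\red(z')$ is within distance $j-j_0$ of $\red(z_1)$, for a constant $j_0$.

Now truncate (\ref{e:theta}) to the points $\tau$ within this distance. Take the leading coefficient at $z_1$ and apply (\ref{e:cross}). The terms $\ell_v(z_1-\bar z_1)$ cancel because the degrees are zero. Apart from the terms $\frac12n(z')\ell_v(x(b))$, and an error tending to $0$, what remains depends only on $j$ and $\red(z_1)$. This proves (\ref{e:eps}).
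\end{proof}

\section{Computation of the Derived Height} \label{s:comp}

\subsection{Orbital Integrals}

The first lemma accounts for the factors $O_\fp$ with $\fp\in R$.

\begin{lemma} \label{l:orbit}
Let $b\in G_{(v)}(F)$ with $x=x(b)\neq0,1$. Then $\mu_b=\sum_{\gamma\in\Gamma}\gamma b\delta$ is a $\Z$-valued measure, and
\[ \mu_b(\vartheta)=\prod_{\fp\in R}(-\ell_\fp(x^*)). \]
\end{lemma}

\begin{proof}
The points $b(0)$ and $b(\infty)$ lie in $F_\fp^*$ and have ratio $x^*$. For $\phi\in\St_\fp$, the function
\[ (\iota_\fp\phi)(t)=\phi(t\,b(0))-\phi(t\,b(\infty)) \]
on $F_\fp^*$ has compact support. The map $\iota_\fp$ is equivariant, and $\mu_b$ is obtained by applying $\bigotimes\iota_\fp$ and summing over $\Gamma$.

Work modulo $p^N$. Applying the formula for $\iota_\fp$ to $-\ell_\fp1_{\cO_\fp}$ gives $-\ell_\fp(x^*)1_{\cO_\fp}$ plus a function of compact support on $F_\fp^*$. Hence $\iota_\fp c_\fp$ is cohomologous to $-\ell_\fp(x^*)$ times the cocycle $t\mapsto(1-t)1_{\cO_\fp}$. For $\fp=\fp_i$ the latter cocycle vanishes at $u_j$ when $j\neq i$. So the value of the cup product of these cocycles on the fundamental cycle is the characteristic function of
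\[ \{t\in T_R: 0\leq\ord_{\fp_i}t<h_i\text{ for all }i\}. \]
This set contains exactly one element of $\Gamma$.
\end{proof}

Let $V$ be the volume of $T(F)\backslash T(\A)$. If the image of $\widehat\cO_K^*$ had volume one, this volume would be
\[ \frac{h_K}{h_F\,[\cO_K^*:\cO_F^*]}=2^{1-d}L(\chi,0) \]
by the class number formula, where $h_K$ and $h_F$ are the class numbers. That image has index $2$ in $T(F_v)$ at each ramified prime. Each inert prime of $\Sigma$ has Euler factor $2$. Therefore
\begin{equation} \label{e:V}
V=2^{1-d-\#\Sigma}L_\Sigma(\chi,0).
\end{equation}

\begin{prop} \label{p:geometric}
For $Q\in\fa$ the sequence $A_n(Q)$ converges, and
\[ \sH(f_Q)=\frac1{2V}\lim_{n\to\infty}A_n(Q)+m''(Q)\,\sR_p(\chi)\log_p\N\fl. \]
\end{prop}

\begin{proof}
The split primes are covered by Lemma~\ref{l:good}. Let $v$ be a prime that does not split. By Lemmas~\ref{l:good} and~\ref{l:bad} and by (\ref{e:QD}), the measure $\mu_{f_Q,w,t}$ is the pointwise limit on $\St$, as $n\to\infty$, of
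\[ \tfrac12\sum_b\nu_v(x(b))\,D_Q(b^{-1}t^{R,v})\ t_R^{-1}b\delta. \]
Here $b$ runs over the nontrivial classes in $G_{(v)}(F)/T(F)$ with $x(b)y_v\in\cO_v$. The sum is finite on each element of $\St$, and it is independent of $n$ if $v\notin\Sigma$. These measures have values in $\frac12\Z_p$, so the limit commutes with $I$. Since $\nu_v(1)=0$, only classes with $x(b)\in\Xi_v$ contribute.

Group the terms into $\Gamma$-orbits and apply Lemma~\ref{l:orbit}. Modulo any power of $p$ this is a rearrangement of a finite sum. Next integrate over $T(F)\backslash T(\A)$. Within each double coset, the sum over $T(F)/\Gamma$ unfolds the integral to $\Gamma\backslash T(\A)$. The volume of $\Gamma\backslash T_R$ is $h$, which cancels the denominator in $I$. For the basis element $\hT_k$, the double coset with invariant $x=x(b)$ thus contributes
\[ \frac1{2V}\,\nu_v(x)\prod_{\fp\in R}O_\fp(x)\prod_{u\notin R\cup\{v\}}\ \iint_{T(F_u)^2}\phi_u(t'b^{-1}t)\,dt\,dt', \]
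where $\phi_\fl=\hT_k$ and $\phi_u=1_{U_u}$ for $u\neq\fl$. We check that the last integral is $O_u(x)$.

\begin{itemize}
\item If $u\in\Sigma$, both are $1$.
\item If $u\notin\Sigma$ is inert, then $T(F_u)\subset U_u$, and the maximal order is $\cO_{K,u}\oplus\cO_{K,u}j$ with $j^2=1$. So $b\in U_u$ if and only if $x\in\cO_u$. Since $\ord_ux^*$ is even, $O_u(x)$ is also $1$ for $x\in\cO_u$ and $0$ otherwise.
\item If $u$ is split, put $i=\ord_uy_u$. The integral counts the possible valuations of the four entries of an integral matrix with invariant $x$ and determinant of valuation $i$. The diagonal valuations have sum $i+\ord_u(1-x)$, and the other two have sum $i+\ord_ux$. Each such quadruple of nonnegative integers occurs once, and their number is $O_u(x)$.
\end{itemize}

We have obtained $(2V)^{-1}$ times the part of (\ref{e:An}) indexed by $v$, except that $xy$ is not required to be integral at $S-\{v\}$. At $u\in\Sigma-\{v\}$ this requirement is automatic for large $n$, because $\chi_u(x^*)=-1$ bounds $|x|_u$. If it fails at $\fp\in R$, then $x^*\equiv1\pmod{p^{n!}\cO_\fp}$. Then $O_\fp(x)$ tends to $0$ with $n$, uniformly in $x$ and $v$. Summing over $v$ completes the proof.
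\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We must show that
\[ \varepsilon=\sH_{p,\Sigma}(\chi)-\frac{L_1}{L_\Sigma(\chi,0)} \]
is zero. By Proposition~\ref{p:indep} this number does not depend on $\fl$, and by (\ref{e:mf}) we have $\sH(f_Q)=m(Q)\sH_{p,\Sigma}(\chi)$. Extend Proposition~\ref{p:geometric} linearly to $\fa\otimes\Q_p$. Comparing it with Proposition~\ref{p:analytic} and using (\ref{e:V}), we find that
\begin{equation} \label{e:final}
\varepsilon\,m(Q)=(m'+m'')(Q)\ \sR_p(\chi)\log_p\N\fl
\end{equation}
for all $Q$ in the nonzero ideal $\fa\fb$. Embed $\Q_p$ in $\C$. If $\sR_p(\chi)=0$, then $\varepsilon=0$ by Lemma~\ref{l:m}.

Suppose that $\sR_p(\chi)\neq0$, and put $\alpha=\varepsilon/(\sR_p(\chi)\log_p\N\fl)$. By (\ref{e:final}), the linear form $\alpha m-m'-m''$ on $\fa\otimes\C$ vanishes on a nonzero ideal. The forms $m$, $m'$ and $m''$ are defined over $\Q$. So the same holds with $\alpha$ replaced by $\sigma(\alpha)$, for any automorphism $\sigma$ of $\C$. Then $(\alpha-\sigma(\alpha))m$ vanishes on the intersection of the two ideals, and Lemma~\ref{l:m} gives $\sigma(\alpha)=\alpha$. Hence $\alpha\in\Q$, that is,
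\[ \varepsilon/\sR_p(\chi)\in\Q\cdot\log_p\N\fl. \]
This holds for every split prime $\fl\notin S$. For two such primes of different residue characteristics, the numbers $\log_p\N\fl$ are linearly independent over $\Q$. Therefore $\varepsilon=0$. \qed

\end{document}
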